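\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\tO}{\tilde{\mathcal O}}
\newcommand{\RR}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\ba}{\mathbf a}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\D}{\Delta}
\newcommand{\Om}{\Omega}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}

\begin{document}

\title{\bf Nuclearity and the Split Property\\ on Minkowski Spacetime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider local, translation covariant nets of von Neumann algebras in at least three space dimensions. We prove that Buchholz-Wichmann nuclearity, modular nuclearity and the $L^2$-nuclearity condition of Buchholz, D'Antoni and Longo are equivalent. For conformal nets they hold precisely when $\Tr(e^{-sL_0})<\infty$ for all $s>0$. We also prove a converse to the Buchholz-Wichmann theorem: the split property implies nuclearity at low temperature, and the distal split property is equivalent to it. Both results rest on a hypercontractive estimate that holds in every such net. Finally we show that the massive scalar free field is $L^2$-nuclear in every dimension.
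\end{abstract}

\section{Introduction}

Locality and positivity of the energy do not limit the number of degrees of freedom that a quantum field theory may have in a bounded region. Two further requirements are commonly imposed for this purpose, one quantitative and one qualitative.

The quantitative one is the {\em Buchholz-Wichmann (BW) nuclearity condition} \cite{BW}. Let $\cA(\cO)$ be the von Neumann algebra of a double cone $\cO$, $H$ the Hamiltonian and $\Om$ the vacuum vector. The condition asks that the maps
\[
\Theta_{\beta,\cO}:\cA(\cO)\to\cH,\qquad A\mapsto e^{-\beta H}A\Om ,
\]
be nuclear for $\beta>0$. It bounds the density of localized states. In its variant called {\em modular nuclearity} \cite{BDL1,BDL2}, the operator $e^{-\beta H}$ is replaced by a power of the modular operator $\D_{\tO}$ of a larger double cone $\tO\Supset\cO$.\footnote{We write $\cO\Subset\tO$ if the open double cone $\tO$ contains the closure of $\cO$.}

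The qualitative one is the {\em split property} \cite{DL}. The inclusion $\cA(\cO)\subset\cA(\tO)$ is split if multiplication extends to an isomorphism of $\cA(\cO)\,\bar\otimes\,\cA(\tO)'$ onto $\cA(\cO)\vee\cA(\tO)'$; this is the case if there is a type I factor between the two algebras. The net has the split property if this holds whenever $\cO\Subset\tO$. It has the {\em distal} split property if for every $\cO$ it holds for some $\tO$.

Nuclearity, with suitable bounds on the nuclear norms, implies the split property \cite{BW,BDF}. In the opposite direction it is known that the split property makes the maps $\Theta_{\beta,\cO}$ compact \cite{BDL1,BDL2}. Compactness carries no bound on the density of states, and nuclearity has been regarded as an assumption of a stronger kind. See \cite{Fe} for a survey, and \cite{Fi} for a description of abstract split inclusions in terms of operator spaces.

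A third condition was introduced by Buchholz, D'Antoni and Longo \cite{BDL3}. Their {\em $L^2$-nuclearity} asks that
\[
T_{\tO,\cO}\equiv\D_{\tO}^{1/4}\D_{\cO}^{-1/4}
\]
be of trace class. For M\"obius covariant nets on the circle they showed that this is equivalent to the trace class condition $\Tr(e^{-sL_0})<\infty$ for the conformal Hamiltonian, and that it implies modular and BW-nuclearity. They verified it for the massless scalar field and found that it fails for inclusions of wedges. They left two questions. The first is whether $L^2$-nuclearity holds for the massive free field, or is instead peculiar to conformal theories. The second, posed for chiral theories, is whether BW-nuclearity implies the trace class condition.

For diffeomorphism covariant nets on the circle, the split property \cite{MTW} and the trace class condition \cite{HT} are now known to be automatic. The proofs use the Virasoro algebra and have no analogue in higher dimensions. The operators $T_{\tO,\cO}$ have also been proposed as regulators in non-conformal theories \cite{CLL}, but to our knowledge they were not known to be of trace class in any massive model.

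Our first result is that, on Minkowski spacetime with $d\geq3$ space dimensions, the implications of \cite{BDL3} can be reversed in every local net:
\[
\text{BW-nuclearity}\ \Longleftrightarrow\ \text{modular nuclearity}\ \Longleftrightarrow\ L^2\text{-nuclearity}
\]
(Theorem \ref{equiv}). No conformal or Lorentz symmetry, no mass gap and no bound on the nuclear norms is assumed. For conformal nets the three conditions are equivalent to the trace class condition, which answers the second question in these dimensions. We answer the first question affirmatively in every dimension (Proposition \ref{free}).

Our second result is a converse to the theorem of Buchholz and Wichmann. For $d\geq3$ we prove
\[
\text{distal split property}\ \Longleftrightarrow\ \text{each }\Theta_{\beta,\cO}\text{ is nuclear for $\beta$ large}
\]
(Theorem \ref{converse}). If the net has the split property, then $\Theta_{\beta,\cO}$ is nuclear as soon as $\beta$ exceeds a universal multiple of the radius of $\cO$. In a conformal net the split property thus forces the scaling dimensions to be discrete, of finite multiplicity, and of at most exponential density. We do not prove that the split property gives nuclearity for {\em all} $\beta>0$.

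The obstacle in both problems is the same. An operator $A$ with $\|A\Om\|=1$ may be concentrated on a spectral projection of very small vacuum probability, and such operators are barely seen by a condition on the unit ball of $\cA(\cO)$. We show that they create states of high energy. For every $\gamma<1$ there is a number $b$, independent of the net, such that
\begin{equation}\label{intro}
e^{-brH}Xe^{-brH}\leq(\Om,X\Om)^\gamma
\end{equation}
whenever $0\leq X\leq1$ is localized in a double cone of radius $r$. This is a model independent analogue of Nelson's hypercontractivity of the free field \cite{N}. It is false for $d=2$.

Several of the tools are borrowed. The proof of \eqref{intro} starts from a double commutator inequality of the kind used for the Goldstone theorem \cite{LPW}. Locality turns it into a bound on a spatial integral, in the spirit of \cite{Bu}, and we then differentiate along a variable exponent as Gross and Herbst do \cite{Gr,Le}. The enlargement of a rare event in Section \ref{secsplit} imitates a familiar argument in concentration of measure \cite{Le}. The analytic function in Lemma \ref{disc} comes from \cite{BDF}, and covering numbers were used for phase space conditions in \cite{BDL2}.

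The paper is organized as follows. Sections \ref{secineq} and \ref{sechyper} contain the proof of \eqref{intro}. Section \ref{secmod} compares modular operators with the Hamiltonian and is valid in every dimension. The two main theorems are proved in Sections \ref{secequiv} and \ref{secsplit}. Section \ref{secmodels} treats conformal nets and the free field.

\section{An operator inequality for local observables}\label{secineq}

\subsection{The setting}

A {\em local net} on $\RR^{1+d}$ assigns to each open double cone $\cO$ a von Neumann algebra $\cA(\cO)$ on a Hilbert space $\cH$, with the following properties.

\smallskip
\noindent{\it Isotony and locality.} The assignment preserves inclusions, and the algebras of spacelike separated double cones commute.

\noindent{\it Translation covariance.} There is a continuous unitary representation $U(x)=e^{i(x_0H-\bx\cdot\mathbf P)}$ such that $\alpha_x\equiv{\rm Ad}\,U(x)$ maps $\cA(\cO)$ onto $\cA(\cO+x)$.

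\noindent{\it Positive energy.} $|\mathbf P|\leq H$.

\noindent{\it Vacuum.} The $U$-invariant vectors are the multiples of a unit vector $\Om$, which is cyclic for every $\cA(\cO)$.
\smallskip

These assumptions do not single out a Lorentz frame, and they pass to finite tensor powers of $\cA$. Scalar products are antilinear in the first entry, and $\omega\equiv(\Om,\,\cdot\,\Om)$. It is standard that $\Om$ is separating for each $\cA(\cO)$ and that every local operator $A$ satisfies
\begin{equation}\label{cluster}
\alpha_{\bx}(A)\to\omega(A)1\quad\text{weakly as }|\bx|\to\infty ,
\end{equation}
where $\bx$ denotes a spatial translation \cite{A}.

We use the norm $|x|\equiv|x_0|+|\bx|$ and put $\cO_r\equiv\{|x|<r\}$, $\cA_r\equiv\cA(\cO_r)$. The double cones $\cO_r$ and $\cO_s+x$ are spacelike separated if $|\bx|-|x_0|\geq r+s$.

Unless otherwise stated, $d\geq3$. Constants denoted by $C$ depend only on $d$. Those denoted by $K$ may also depend on the net and on the regions and parameters under discussion.

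\subsection{Regular operators}

Let $B$ be a bounded operator such that $x\mapsto\alpha_x(B)$ is of class $C^1$ in norm. For $v\in\RR^{1+d}$ put $\partial_vB\equiv\frac{d}{ds}\alpha_{sv}(B)|_{s=0}$ and $G_v\equiv v_0H-\mathbf v\cdot\mathbf P$. Then $B$ and $e^{zB}$ preserve the domain of $G_v$, we have $\partial_vB=i[G_v,B]$, and Duhamel's formula gives
\begin{equation}\label{duh}
e^{-zB}G_ve^{zB}=G_v-i\int_0^ze^{-wB}(\partial_vB)e^{wB}\,dw,\qquad z\in\mathbb C.
\end{equation}
We call a bounded, positive, invertible operator $Y$ {\em $\kappa$-regular} if $x\mapsto\alpha_x(Y)$ is $C^1$ in norm and
\[
\pm\,\partial_vY\leq\kappa|v|\,Y,\qquad v\in\RR^{1+d}.
\]

\begin{Lemma}\label{smear}
Let $r>0$ and $L\geq L_0\equiv4d+6$. There is a probability density $g$ on $\cO_r$, which is a non-increasing function of $|x|$, such that for every operator $0\leq X\leq1$ the operator
\begin{equation}\label{Y}
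Y\equiv e^{-L}+\int g(x)\alpha_x(X)\,dx
\end{equation}
is $\kappa$-regular with $\kappa=2L/r$.
\end{Lemma}
\begin{proof}
Take $g(x)=c\,(e^{-\kappa|x|}-e^{-2L})_+$, with $c$ fixed by normalization. On $\cO_{r/4}$ we have $g\geq ce^{-L/2}/2$. Hence $c\,{\rm vol}(\cO_r)\leq2\cdot4^{d+1}e^{L/2}\leq e^{L}$.

The function $g$ is Lipschitz with compact support. So $x\mapsto\alpha_x(Y)$ is $C^1$ in norm and $\partial_vY=-\int\partial_vg(x)\alpha_x(X)dx$. Almost everywhere
\[
|\partial_vg|\leq\kappa|v|\big(g+ce^{-2L}1_{\cO_r}\big),
\]
and the second term in brackets has integral at most $e^{-L}$. The claim follows.
\end{proof}

The operator \eqref{Y} satisfies $Y\leq2$, so that
\begin{equation}\label{Ypow}
Y\leq2\,Y^{2\theta},\qquad0<\theta\leq1/2 .
\end{equation}
The point of regularity is the next bound, which does not involve $\|\log Y\|$.

\begin{Lemma}\label{comm}
Let $Y$ be $\kappa$-regular and $\Lambda\equiv\log Y$. Then
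\[
\big\|[\Lambda,\,Y^s(\partial_v\Lambda)Y^{-s}]\big\|\leq16\kappa|v|,\qquad-1/8\leq s\leq1/8 .
\]
\end{Lemma}
\begin{proof}
Write $\partial_vY=Y^{1/2}ZY^{1/2}$, so that $\|Z\|\leq\kappa|v|$. With $k(u)\equiv\frac{\pi}{2\cosh^2\pi u}$ we have
\[
\partial_v\Lambda=\int_0^\infty(t+Y)^{-1}Y^{1/2}ZY^{1/2}(t+Y)^{-1}dt=\int_\RR k(u)\,Y^{iu}ZY^{-iu}du .
\]
If $Y$ has finite spectrum, the second equality is the formula $\int k(u)e^{iuy}du=\frac{y/2}{\sinh(y/2)}$. In general it follows by norm approximation of $Y$ with $Z$ fixed.

Thus $Y^{iw}(\partial_v\Lambda)Y^{-iw}=\int k(u-w)Y^{iu}ZY^{-iu}du$ for real $w$, and by analyticity for $|\Im w|<1/2$. Now $\int k=1$ and $|k(u+is)|\leq2k(u)$ for $|s|\leq1/4$. So the entire function $z\mapsto Y^z(\partial_v\Lambda)Y^{-z}$ is bounded by $2\kappa|v|$ on the strip $|\Re z|\leq1/4$. The lemma is Cauchy's estimate for its derivative.
\end{proof}

\subsection{A sum rule}

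We allow localization in two double cones, as this is needed in Section \ref{secsplit}. The constants do not depend on their distance.

\begin{Prop}\label{transport}
Let $Y\in\cA_R\vee\alpha_{\ba}(\cA_R)$ be $\kappa$-regular, where $\ba\in\RR^d$ is arbitrary, and let $\Lambda=\log Y$. For every unit vector $\psi$ in the domain of $H$,
\[
|(\psi,\Lambda\psi)-\omega(\Lambda)|\leq CR\sqrt{\kappa\,(\psi,H\psi)} .
\]
\end{Prop}
\begin{proof}
Put $E\equiv(\psi,H\psi)$ and $f(\bx)\equiv(\psi,\alpha_{\bx}(\Lambda)\psi)$. Let $S\subset\RR^d$ be the union of the open balls of radius $3R$ centred at $0$, $\ba$ and $-\ba$. Consider points $\bx_1,\dots,\bx_n$ with $\bx_i-\bx_j\notin S$ for $i\neq j$. Both $\Lambda$ and $\partial_v\Lambda$ belong to $\cA_{3R/2}\vee\alpha_{\ba}(\cA_{3R/2})$, and the translates of this algebra by different $\bx_i$ commute.

Let $v=e_0\pm e_j$, with $e_0,\dots,e_d$ the standard basis. Then $|v|=2$ and $0\leq G_v\leq2H$. For real $h_i$ put $B\equiv\sum_ih_i\alpha_{\bx_i}(\Lambda)$. By locality and Lemma \ref{comm},
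\[
\|[B,\partial_vB]\|=\Big\|\sum_ih_i^2\,\alpha_{\bx_i}([\Lambda,\partial_v\Lambda])\Big\|\leq32\kappa\sum_ih_i^2 .
\]
By \eqref{duh}, the positive operator $e^{-iB}G_ve^{iB}$ differs from $G_v+\partial_vB$ by an operator of norm at most $\frac12\|[B,\partial_vB]\|$. With $f_v(\bx)\equiv(\psi,\alpha_{\bx}(\partial_v\Lambda)\psi)$ we get
\[
0\leq2E+\sum_ih_if_v(\bx_i)+16\kappa\sum_ih_i^2 .
\]
The choice $h_i=-f_v(\bx_i)/32\kappa$ gives $\sum_if_v(\bx_i)^2\leq128\kappa E$. Since $\partial_jf=\frac12(f_{e_0+e_j}-f_{e_0-e_j})$, it follows that
\begin{equation}\label{sum}
\sum_i|\nabla f(\bx_i)|^2\leq128\,d\,\kappa E .
\end{equation}

In particular $|\nabla f|^2\leq C\kappa E$ everywhere. Now let $Q\subset\RR^d$ be compact. Choose $\bx_1,\bx_2,\dots$ successively, $\bx_i$ being a maximum point of $|\nabla f|$ on the compact set $Q\setminus\bigcup_{j<i}(\bx_j+S)$. These points are at least $3R$ apart, so the process stops, and $\int_Q|\nabla f|^2\leq{\rm vol}(S)\sum_i|\nabla f(\bx_i)|^2$. By \eqref{sum},
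\[
\int_{\RR^d}|\nabla f|^2\leq CR^d\kappa E .
\]

Let $\bar f(\rho)$ be the mean of $f$ over the sphere of radius $\rho$. It tends to $\omega(\Lambda)$ as $\rho\to\infty$, by \eqref{cluster}. The pointwise bound gives $|f(0)-\bar f(R)|\leq CR\sqrt{\kappa E}$. Since $d\geq3$, the integral bound gives
\[
|\bar f(R)-\omega(\Lambda)|\leq\Big(\int_R^\infty\rho^{1-d}d\rho\Big)^{1/2}\Big(\int_R^\infty\bar f'(\rho)^2\rho^{d-1}d\rho\Big)^{1/2}\leq CR\sqrt{\kappa E}.\qedhere
\]
\end{proof}

\subsection{The exponential bound}

\begin{Thm}\label{herbst}
There is a constant $C_0$, depending only on $d$, such that for $Y$ as in Proposition \ref{transport} and $0<\theta\leq1/8$,
\begin{equation}\label{exp}
\|Y^\theta e^{-RH}\|\leq\exp\big(\theta\,\omega(\log Y)+C_0\theta^2\kappa R\big).
\end{equation}
In particular
\begin{equation}\label{conc}
\omega(Y^{2\theta})\leq\exp\big(2\theta\,\omega(\log Y)+2C_0\theta^2\kappa R\big).
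\end{equation}
\end{Thm}
\begin{proof}
Let $\dot\Lambda\equiv\partial_{e_0}\Lambda$ and $0\leq s\leq1/8$. By \eqref{duh},
\[
Y^sHY^{-s}=H+i\int_0^sY^u\dot\Lambda Y^{-u}du .
\]
The selfadjoint part of the last term is $\frac i2\int_0^s(Y^u\dot\Lambda Y^{-u}-Y^{-u}\dot\Lambda Y^u)du$. By Lemma \ref{comm} its norm is at most $8\kappa s^2$.

Take $\psi\neq0$ in the domain of $H$. Put $\Lambda_0\equiv\Lambda-\omega(\Lambda)$, $s\equiv\theta t/R$ and $\phi(t)\equiv e^{s\Lambda_0}e^{-tH}\psi$ for $0\leq t\leq R$. With $E\equiv(\phi,H\phi)/\|\phi\|^2$, Proposition \ref{transport} gives
\begin{align*}
\frac12\frac d{dt}\|\phi\|^2&=\frac\theta R(\phi,\Lambda_0\phi)-\Re(\phi,Y^sHY^{-s}\phi)\\
&\leq\big(C\theta\sqrt{\kappa E}-E+8\kappa\theta^2\big)\|\phi\|^2\leq C_0\kappa\theta^2\|\phi\|^2 ,
\end{align*}
where $C_0=8+C^2/4$. Integration from $0$ to $R$ gives \eqref{exp}. Applying the operator in \eqref{exp} to $\Om$ gives \eqref{conc}.
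\end{proof}

\section{Hypercontractivity}\label{sechyper}

We first show how a bound on probabilities yields an approximation by bounded operators. The argument is of a type known from the smoothing of relative entropies, cf.\ \cite{DR}.

\begin{Lemma}\label{decomp}
Let $\cM$ be a von Neumann algebra on $\cH$, $\psi\in\cH$, $a>0$ and $0<\gamma<1$. Suppose that $\|P\psi\|^2\leq a\,\omega(P)^\gamma$ for all projections $P\in\cM$. Then for every $t>0$ we can write $\psi=B\Om+\psi_1$ with
\[
B\in\cM',\qquad\|B\|^2\leq t,\qquad\|\psi_1\|^2\leq a^{1/(1-\gamma)}\,t^{-\gamma/(1-\gamma)} .
\]
\end{Lemma}
\begin{proof}
Let $\varphi\equiv(\psi,\,\cdot\,\psi)$ on $\cM$. Let $\varphi_+$ be the positive part of $\varphi-t\omega$ and $P$ its support. Then $\varphi_+(1)=\varphi(P)-t\omega(P)\geq0$, so $t\omega(P)\leq a\,\omega(P)^\gamma$. Hence $\omega(P)\leq(a/t)^{1/(1-\gamma)}$ and
\[
\varphi_+(1)\leq a\,\omega(P)^\gamma\leq a^{1/(1-\gamma)}t^{-\gamma/(1-\gamma)} .
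\]
Let $(\pi,\cH_+,\eta)$ be the GNS triple of $\varphi_+$. Since $\varphi\leq t\omega+\varphi_+$, the formula $\sqrt t\,A\Om\oplus\pi(A)\eta\mapsto A\psi$, $A\in\cM$, defines a contraction on an invariant subspace of $\cH\oplus\cH_+$. Extend it by zero on the orthogonal complement. The result is a contraction $(V_1,V_2):\cH\oplus\cH_+\to\cH$ which intertwines the actions of $\cM$. Take $B=\sqrt t\,V_1$ and $\psi_1=V_2\eta$.
\end{proof}

\begin{Thm}\label{hyper}
For every $0<\gamma<1$ there is $b=b(\gamma,d)$ such that, in every local net and for every $r>0$,
\begin{equation}\label{H}
\|X^{1/2}e^{-brH}\|^2\leq\omega(X)^\gamma,\qquad X\in\cA_r,\quad0\leq X\leq1 .
\end{equation}
\end{Thm}
\begin{proof}
It suffices to prove \eqref{H} with an extra factor on the right which does not depend on the net. Indeed, we may then apply it to $X^{\otimes n}$ in the $n$-th tensor power of $\cA$, take $n$-th roots and let $n\to\infty$. As $\Om$ is separating, we may assume $\omega(X)>0$.

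{\it Part 1: a small exponent.} Write $\omega(X)=e^{-L}$. Because of the extra factor we may assume $L\geq L_0$. The operator $Y$ in \eqref{Y} belongs to $\cA_{2r}$ and is $(2L/r)$-regular. Moreover $\omega(\log Y)\leq\log\omega(Y)=\log2-L$. With $\theta\equiv1/(8C_0)$, Theorem \ref{herbst} gives
\[
\|Y^\theta e^{-2rH}\|\leq2e^{-\theta L+4C_0\theta^2L}=2e^{-\theta L/2}.
\]
Let $\psi$ be a unit vector, $\phi\equiv e^{-2rH}\psi$ and $F(x)\equiv\|X^{1/2}U(-x)\phi\|$. By \eqref{Ypow},
\[
\int g(x)F(x)^2dx\leq(\phi,Y\phi)\leq8e^{-\theta L}.
\]
We have $|F(x)-F(0)|\leq|x|\,\|H\phi\|\leq|x|/2r$. So, with $a\equiv F(0)\leq1$, we get $F\geq a/2$ on $\cO_{ar}$. As $g$ is non-increasing in $|x|$, its integral over $\cO_{ar}$ is at least $a^{d+1}$. Therefore $a^{d+3}\leq32e^{-\theta L}$. This proves \eqref{H} with $b=2$ and $\gamma=2\theta/(d+3)$.

{\it Part 2: raising the exponent.} Suppose that \eqref{H} holds for a pair $(\gamma,b)$. Choose $n>1$ so large that
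\[
h\equiv\frac2\pi\arctan\frac{n-1}b\geq1-\frac{1-\gamma}4 .
\]
Let $X\in\cA_r$ be as in \eqref{H} and let $\psi=e^{-bnrH}\psi_0$ with $\|\psi_0\|=1$. By \eqref{H} for the radius $nr$, Lemma \ref{decomp} applies to $\psi$ with $\cM=\cA_{nr}$ and $a=1$. For $t=\omega(X)^{-(1-\gamma)/2}$ it gives $\psi=B\Om+\psi_1$ with $B\in\cA_{nr}'$, $\|B\|^2\leq t$ and $\|\psi_1\|^2\leq\omega(X)^{\gamma/2}$. By \eqref{H} for the radius $r$,
\[
\|X^{1/2}e^{-brH}\psi_1\|^2\leq\omega(X)^{3\gamma/2}.
\]
The function $z\mapsto X^{1/2}e^{izH}B\Om$ is holomorphic in the upper half plane, and continuous and bounded by $\|B\|$ on its closure. For real $z$ with $|z|\leq(n-1)r$ it equals $e^{izH}Be^{-izH}X^{1/2}\Om$, so there it is bounded by $\|B\|\,\omega(X)^{1/2}$. This interval has harmonic measure $h$ at the point $ibr$. By the two constants theorem,
\[
\|X^{1/2}e^{-brH}B\Om\|^2\leq t\,\omega(X)^h\leq\omega(X)^{\gamma+(1-\gamma)/4}.
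\]
So \eqref{H} holds, with an extra factor $4$, for
\[
b'=(n+1)b,\qquad\gamma'=\gamma+\min\{\gamma/2,\,(1-\gamma)/4\}.
\]
We remove the factor and iterate. The exponents increase to $1$, which proves the theorem.
\end{proof}

We put $b_0\equiv b(1/2,d)$.
\smallskip

\noindent{\it Remark.} The theorem fails for the massless scalar field with $d=2$. There, for every $u\in\RR$, the field can be shifted by the constant $u$ throughout $\cO_r$ by coherent states of arbitrarily small energy. They all restrict to the same state $\omega_u$ of $\cA_r$, and \eqref{H} would give $\omega_u(X)\leq\omega(X)^\gamma$. This is false for large $u$ if $X$ is the projection onto the positive spectrum of a field smeared with a positive test function.

\section{Modular operators and energy damping}\label{secmod}

In this section $d\geq1$ is arbitrary. For double cones $\cO\subset\tO$ we denote by $\D,J$ and $\tilde\D,\tilde J$ the modular operators and conjugations of $\cA(\cO)$ and $\cA(\tO)$ with respect to $\Om$. The Schatten classes are denoted by $\cS_p$, $p>0$, and the singular values of an operator $V$ by $s_1(V)\geq s_2(V)\geq\dots$

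We recall the following facts from \cite{BDL1} and \cite[Sect.\ 2, 5]{BDL3}. For $0\leq\Re z\leq1/2$ the map $A\mapsto\D^zA\Om$ is a contraction from $\cA(\cO)$ to $\cH$, and
\[
T_{\tO,\cO}(z)\,\D^zA\Om=\tilde\D^zA\Om,\qquad A\in\cA(\cO),
\]
defines a contraction $T(z)=T_{\tO,\cO}(z)$ on $\cH$. It is weakly continuous in $z$, and holomorphic inside the strip. We put $T_{\tO,\cO}\equiv T_{\tO,\cO}(1/4)$ and $T_{R,r}\equiv T_{\cO_R,\cO_r}$. The definition gives
\begin{equation}\label{Tprop}
T(z+it)=\tilde\D^{it}T(z)\D^{-it},\qquad\tilde JT(\lambda)J=T(1/2-\lambda),
\end{equation}
for real $t$ and $0\leq\lambda\leq1/2$. It also shows that $T(z)$ is multiplicative along chains of inclusions.

\begin{Lemma}\label{chain}
Let $\cO^0\subset\cO^1\subset\dots\subset\cO^k$ be double cones and $p\geq1$. If $T_{\cO^j,\cO^{j-1}}\in\cS_p$ for all $j$, then $T_{\cO^k,\cO^0}(\lambda)$ and $T_{\cO^k,\cO^0}(1/2-\lambda)$ belong to $\cS_{p/(4k\lambda)}$ for $0<\lambda\leq1/4$.
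\end{Lemma}
\begin{proof}
For a single inclusion, $T(z)$ is bounded in operator norm on $\Re z=0$ and in $\cS_p$ on $\Re z=1/4$, by \eqref{Tprop}. The three lines theorem for Schatten classes \cite[Thm.\ 2.9]{Si} gives $T(\lambda)\in\cS_{p/(4\lambda)}$. Now use H\"older's inequality for the product of the $k$ factors, and the second identity in \eqref{Tprop}.
\end{proof}

\subsection{First estimate}

For $\beta>0$ consider the spacelike arc
\[
\Gamma_\beta\equiv\{2\beta(\sinh\chi,\cosh\chi,0,\dots,0):|\chi|\leq\log2\}.
\]
Its points satisfy $|\bx|-|x_0|\geq\beta$.

\begin{Lemma}\label{boost}
There is a probability measure $\nu$ on $\Gamma_\beta$ such that
\[
\|e^{-\beta H}\xi\|^{10}\leq\int_{\Gamma_\beta}|(\xi,U(x)\xi)|\,d\nu(x),\qquad\|\xi\|\leq1 .
\]
\end{Lemma}
\begin{proof}
The function
\[
F(z)\equiv\Big(\xi,\exp\frac i2\Big(z(H-P_1)-\frac{4\beta^2}z(H+P_1)\Big)\xi\Big)
\]
is holomorphic and bounded by $1$ in the upper half plane, and continuous up to $\RR\setminus\{0\}$. We have $F(2i\beta)=\|e^{-\beta H}\xi\|^2$. For $z=2\beta e^\chi\in[\beta,4\beta]$ we have $F(z)=(\xi,U(x)\xi)$, with $x$ the corresponding point of $\Gamma_\beta$.

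At the point $2i\beta$ this interval has harmonic measure $h=\pi^{-1}\arctan(3/4)>1/5$. Let $\nu$ be the normalized restriction of the harmonic measure to it. Then
\[
\log|F(2i\beta)|\leq h\int\log|F|\,d\nu\leq h\log\int|F|\,d\nu ,
\]
and the lemma follows because $|F(2i\beta)|\leq1$.
\end{proof}

Let $E_k$, $k\geq0$, be the spectral projection of $\D$ for the interval $(e^{-k-1},e^{-k}]$. The last assertion below is a weak form of an inequality in \cite{BDL2}.

\begin{Cor}\label{bdl}
Let $\cO\subset\cO_r$, $\beta>0$ and $\eta\equiv\frac15\min\{1,\beta/2r\}$. Then $\|e^{-\beta H}E_k\|\leq e^{-\eta k/2}$. Consequently $e^{-\beta H}\D^{-\lambda}$ is bounded for $0\leq\lambda<\eta/2$.
\end{Cor}
\begin{proof}
Let $A\in\cA(\cO)$ with $\|A\Om\|=1$. For $x\in\Gamma_{2r}$, locality gives
\[
|(A\Om,U(x)A\Om)|=|\omega(\alpha_x(A)A^*)|\leq\|A^*\Om\|^2 .
\]
So $\|e^{-2rH}A\Om\|\leq\|A^*\Om\|^{1/5}$ by Lemma \ref{boost}. As $\beta\mapsto\log\|e^{-\beta H}A\Om\|$ is convex and non-increasing, $\|e^{-\beta H}A\Om\|\leq\|A^*\Om\|^\eta$. Since $\cA(\cO)\Om$ is a core for $\D^{1/2}$, we obtain $\|e^{-\beta H}\xi\|\leq\|\xi\|^{1-\eta}\|\D^{1/2}\xi\|^\eta$ on the domain of $\D^{1/2}$. This gives the first assertion. The second follows by summing over $k$.
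\end{proof}

\subsection{Second estimate}

\begin{Lemma}\label{disc}
Let $A,B$ be bounded operators such that $B$ commutes with $e^{itH}Ae^{-itH}$ for $|t|\leq\delta$. Let $0<\beta<\delta$ and $h\equiv1-\frac2\pi\arcsin(\beta/\delta)$. Then
\[
|\omega(BA)|^2\leq\|B\Om\|\,\|B^*\Om\|\,\big(\|A\Om\|\,\|A^*\Om\|\big)^{1-h}\big(\|e^{-\beta H}A\Om\|\,\|e^{-\beta H}A^*\Om\|\big)^h .
\]
\end{Lemma}
\begin{proof}
Put $F(z)\equiv(B^*\Om,e^{izH}A\Om)$ for $\Im z\geq0$ and $F(z)\equiv(A^*\Om,e^{-izH}B\Om)$ for $\Im z\leq0$. The two expressions agree on $[-\delta,\delta]$. So $F$ is holomorphic in the disc $|z|<\delta$ and continuous on its closure, and $\log|F(0)|$ is at most the mean of $\log|F|$ over the boundary.

On the upper semicircle $|F|\leq\|B^*\Om\|\,\|A\Om\|$. On the part where $\Im z\geq\beta$, which is a fraction $h$ of the semicircle, $|F|\leq\|B^*\Om\|\,\|e^{-\beta H}A\Om\|$. On the lower semicircle the same bounds hold with $A^*,B$ in place of $A,B^*$.
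\end{proof}

We say that $\cO\subset\tO$ has {\em margin} $\delta$ if $\cO+te_0\subset\tO$ for $|t|\leq\delta$.

\begin{Cor}\label{holder}
If $\cO\subset\tO$ has margin $\delta>0$, then every $\xi\neq0$ in the domain of $\D^{1/2}$ satisfies
\[
\|\tilde\D^{1/4}\xi\|^2\leq\|\xi\|\,\|\D^{1/2}\xi\|\left(\frac{\|e^{-\delta H/2}\xi\|}{\|\xi\|}\right)^{1/3}.
\]
\end{Cor}
\begin{proof}
Let $\xi=A\Om$ with $A\in\cA(\cO)$, and let $B\equiv\tilde JA\tilde J\in\cA(\tO)'$. Then $\omega(BA)=\|\tilde\D^{1/4}\xi\|^2$, $\|B\Om\|=\|\xi\|$ and $\|B^*\Om\|=\|A^*\Om\|=\|\D^{1/2}\xi\|$. Apply Lemma \ref{disc} with $\beta=\delta/2$, so that $h=2/3$, and use $\|e^{-\beta H}A^*\Om\|\leq\|A^*\Om\|$. The general case follows by closure.
\end{proof}

\subsection{The singular values of $T$}

For a set $\Sigma\subset\cH$ let $N(\Sigma,\mu)$ be the least number of closed balls of radius $\mu$ that cover $\Sigma$. We say that $\Sigma$ has {\em order at most} $q$ if
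\[
\log N(\Sigma,\mu)\leq K\mu^{-q},\qquad0<\mu\leq1 .
\]
This property passes to subsets, closures, multiples and sums. Its relation to singular values is recalled in Appendix \ref{appcov}. The relevant sets are
\begin{align*}
\cB_r&\equiv\{A\Om:A=A^*\in\cA_r,\ \|A\|\leq1\},\\
\cK_r&\equiv\{A\Om:A=A^*\in\cA_r,\ \|A\Om\|\leq1\}.
\end{align*}

\begin{Prop}\label{sing}
Let $\cO\subset\cO_r$ and let $\cO\subset\tO$ have margin $\delta>0$. If $e^{-\delta H/2}\cK_r$ has order at most $q$, then $T_{\tO,\cO}\in\cS_p$ for every $p\geq1$ with $p>6q$.
\end{Prop}
\begin{proof}
Put $T\equiv T_{\tO,\cO}$, $V\equiv e^{-\delta H/2}$ and $E\equiv\sum_{k\geq0}E_k$. Let $\xi\in E\cH$ with $\|\xi\|\leq1$, and let $\xi^*\equiv J\D^{1/2}\xi$, so that $\|\xi^*\|\leq1$. The vectors $(\xi+\xi^*)/2$ and $(\xi-\xi^*)/2i$ are fixed by $J\D^{1/2}$, hence they lie in the closure of $\cK_r$. So $VE$ maps the unit ball onto a set of order at most $q$. By Lemma \ref{cover} and Corollary \ref{bdl},
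\[
s_n(VE_k)\leq\min\{Kn^{-1/q},\,e^{-\eta k/2}\}
\]
for some $\eta>0$.

For $\xi\in E_k\cH$ we have $\|\xi\|\,\|\D^{1/2}\xi\|\leq e^{1/2}\|\D^{1/4}\xi\|^2$. Thus Corollary \ref{holder} gives
\[
\frac{\|T\D^{1/4}\xi\|}{\|\D^{1/4}\xi\|}\leq2\left(\frac{\|V\xi\|}{\|\xi\|}\right)^{1/6}.
\]
Since $\D^{1/4}$ is a bounded invertible map of $E_k\cH$, the min-max principle yields, for $0<\varepsilon<1$,
\[
s_n(TE_k)\leq2\,s_n(VE_k)^{1/6}\leq K\,n^{-(1-\varepsilon)/(6q)}\,e^{-\varepsilon\eta k/12}.
\]
Choose $\varepsilon$ with $p(1-\varepsilon)>6q$. Then $\sum_k\|TE_k\|_p<\infty$, so $TE\in\cS_p$. Finally $J(1-E)J\leq E$, and $T(1-E)=\tilde JT\,J(1-E)J\,J$ by \eqref{Tprop}. So $T(1-E)\in\cS_p$ as well.
\end{proof}

\section{Nuclearity conditions on Minkowski spacetime}\label{secequiv}

We return to $d\geq3$. A map between Banach spaces is {\em $p$-nuclear}, $0<p\leq1$, if it has the form $\sum_kf_k(\cdot)y_k$ with $\sum_k(\|f_k\|\,\|y_k\|)^p<\infty$. It is {\em nuclear} if it is $1$-nuclear. A bounded map followed by an operator in $\cS_p$ is $p$-nuclear. We write $\Theta_{\beta,r}\equiv\Theta_{\beta,\cO_r}$ and consider the following conditions.

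\smallskip
\noindent{\it $L^2$-nuclearity}: $T_{\tO,\cO}\in\cS_1$ for all $\cO\Subset\tO$.

\noindent{\it Modular nuclearity}: $\Xi_{\tO,\cO}(\lambda):A\in\cA(\cO)\mapsto\tilde\D^\lambda A\Om$ is nuclear for all $\cO\Subset\tO$ and $0<\lambda<1/2$.

\noindent{\it BW-nuclearity}: $\Theta_{\beta,\cO}$ is nuclear for all $\cO$ and $\beta>0$.

\begin{Thm}\label{equiv}
For a local net with $d\geq3$ these three conditions are equivalent. If they hold, then for all $\cO\Subset\tO$, $0<\lambda<1/2$, $\beta>0$ and $0<p\leq1$ the operator $T_{\tO,\cO}(\lambda)$ belongs to $\cS_p$, and the maps $\Xi_{\tO,\cO}(\lambda)$ and $\Theta_{\beta,\cO}$ are $p$-nuclear.
\end{Thm}

\subsection{$L^2$-nuclearity $\Rightarrow$ Modular nuclearity $\Rightarrow$ BW-nuclearity}\label{easy}

These implications go as in \cite{BDL3}. Between $\cO\Subset\tO$ we can insert chains $\cO\Subset\cO^1\Subset\dots\Subset\tO$ of any length, by interpolating the vertices linearly. So $L^2$-nuclearity and Lemma \ref{chain} give $T_{\tO,\cO}(\lambda)\in\cS_p$ for all $p>0$ and $0<\lambda<1/2$. We have the factorizations
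\begin{equation}\label{fact}
\Xi_{\tO,\cO}(\lambda)=T_{\tO,\cO}(\lambda)\,\Xi_{\cO,\cO}(\lambda),\qquad
\Theta_{\beta,\cO}=\big(e^{-\beta H}\tilde\D^{-\lambda}\big)\,\Xi_{\tO,\cO}(\lambda).
\end{equation}
The operator in brackets is bounded for small $\lambda$, by Corollary \ref{bdl}. This proves both implications and the last assertion of the theorem. Note that BW-nuclearity already follows if $T_{R,r}\in\cS_1$ for all $R>r$.

\subsection{Approximation by bounded operators}

The converse depends on the fact that the exponent $2$ in the next statement is the same for all $\beta$.

\begin{Prop}\label{approx}
Given $\beta,r>0$ there is $R\geq r$ with the following property. For all $\xi\in\cK_r$ and $0<\mu\leq1$ there is $B\in\cA_R$ such that
\[
\|B\|\leq\mu^{-2},\qquad\|e^{-\beta H}(\xi-B\Om)\|\leq2\mu .
\]
If $\beta\geq b_0r$, one can take $R=r$ and $B$ selfadjoint.
\end{Prop}
\begin{proof}
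Put $s\equiv\min\{1,\beta/(b_0r)\}$ and $M\equiv\mu^{-2/s}$. Let $\xi=A_1\Om$ with $A_1=A_1^*\in\cA_r$, and let $Q$ be the spectral projection of $|A_1|$ for $(M,\infty)$. Then $\omega(Q)\leq M^{-2}$, and Theorem \ref{hyper} gives $\|e^{-b_0rH}Q\|\leq M^{-1/2}$. By convexity in $\beta$, $\|e^{-\beta H}Q\|\leq M^{-s/2}=\mu$. So the selfadjoint operator $A\equiv(1-Q)A_1$ satisfies
\[
\|A\|\leq M,\qquad\|A\Om\|\leq1,\qquad\|e^{-\beta H}(\xi-A\Om)\|\leq\mu .
\]
If $\beta\geq b_0r$, then $M=\mu^{-2}$ and we take $B=A$.

In general we reduce the norm of $A$ by enlarging the region. Choose $\gamma<1$, and then $\delta>br$ with $b=b(\gamma,d)$, such that
\[
1-\gamma h\leq s/2,\qquad h\equiv1-\frac2\pi\arcsin(br/\delta).
\]
Put $R\equiv r+\delta$; it does not depend on $\xi$ or $\mu$. Theorem \ref{hyper}, applied to $X=A^2/M^2$, gives $\|e^{-brH}|A|\,\|\leq M^{1-\gamma}$. Hence
\[
\|e^{-brH}A^2\Om\|\leq M^{1-\gamma},\qquad\|A^2\Om\|\leq M .
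\]
Let $P$ be a projection in $\cA_R'$. Lemma \ref{disc}, applied to $A^2$ and $P$, gives
\[
\|PA\Om\|^2=\omega(PA^2)\leq M^{1-\gamma h}\,\omega(P)^{1/2}\leq\mu^{-1}\omega(P)^{1/2}.
\]
Now apply Lemma \ref{decomp} to $A\Om$, with $\cM=\cA_R'$, exponent $1/2$, $a=\mu^{-1}$ and $t=\mu^{-4}$. It provides $B\in\cA_R$ with $\|B\|\leq\mu^{-2}$ and $\|A\Om-B\Om\|\leq\mu$.
\end{proof}

\begin{Cor}\label{triple}
Let $\beta,r,R$ be as above. If $e^{-\beta H}\cB_R$ has order at most $q$, then $e^{-\beta H}\cK_r$ has order at most $3q$.
\end{Cor}
\begin{proof}
The set $\Sigma\equiv e^{-\beta H}(\cB_R+i\cB_R)$ has order at most $q$. By the proposition, $N(e^{-\beta H}\cK_r,3\mu)\leq N(\Sigma,\mu^3)$.
\end{proof}

\subsection{BW-nuclearity $\Rightarrow$ $L^2$-nuclearity}

Assume BW-nuclearity. By Lemma \ref{cover}(c), each set $e^{-\beta H}\cB_R$ has order at most $3$. By Corollary \ref{triple}, each set $e^{-\beta H}\cK_r$ has order at most $9$. Every inclusion $\cO\Subset\tO$ has a positive margin, so Proposition \ref{sing} gives $T_{\tO,\cO}\in\cS_{55}$. The exponent does not depend on the inclusion. We may therefore divide a given inclusion into $55$ steps, and Lemma \ref{chain} gives $T_{\tO,\cO}\in\cS_1$. This completes the proof of Theorem \ref{equiv}.\qed

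\section{Deriving nuclearity from the split property}\label{secsplit}

\begin{Thm}\label{converse}
For a local net with $d\geq3$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] For every $r$ there is $R>r$ such that $\cA_r\subset\cA_R$ is split.
\item[\rm(ii)] For every $r$ there is $R>r$ such that $T_{R,r}$ is of trace class.
\item[\rm(iii)] For every $r$ there is $\beta$ such that $\Theta_{\beta,r}$ is nuclear.
\item[\rm(iv)] For every $r$ and $0<p\leq1$ there is $\beta$ such that $\Theta_{\beta,r}$ is $p$-nuclear.
\end{itemize}
Moreover, for $0<p\leq1$ there is a number $c_p$, depending only on $p$ and $d$, with the following property. If the net has the split property, then $T_{c_pr,r}\in\cS_p$ and $\Theta_{c_pr,r}$ is $p$-nuclear for every $r>0$.
\end{Thm}

In the next two subsections we fix $r$ and $D>2r$ such that $\cA_{2r}\subset\cA_D$ is split, and we fix $\beta\geq D+2r$. The algebra $\cM\equiv\cA_{2r}\vee\cA_D'$ carries the normal product state
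\[
\sigma(AB)=\omega(A)\omega(B),\qquad A\in\cA_{2r},\ B\in\cA_D' .
\]
It is faithful, because $\Om\otimes\Om$ is separating for $\cA_{2r}\bar\otimes\cA_D'$. For $x\in\Gamma_\beta$ we have $\alpha_x(\cA_{2r})\subset\cA_D'$.

\subsection{Comparing the vacuum with the product state}

The split property says that an event which is rare for $\sigma$ is rare for $\omega$, but it gives no rate. On slightly smaller regions we can upgrade this to a power law with a universal exponent.

\begin{Prop}\label{power}
There are $\gamma_1>0$, depending only on $d$, and $K<\infty$ such that
\[
\omega(X)\leq K\sigma(X)^{\gamma_1}
\]
for all $x\in\Gamma_\beta$ and all $X\in\cA_r\vee\alpha_x(\cA_r)$ with $0\leq X\leq1$.
\end{Prop}
\begin{proof}
There is $\varepsilon_0>0$ such that every projection $Q\in\cM$ with $\sigma(Q)\leq\varepsilon_0$ satisfies $\omega(Q)\leq1/2$. Otherwise a weak limit point of counterexamples would be a non-zero positive operator annihilated by $\sigma$.

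We may assume $X\neq0$ and write $\sigma(X)=e^{-L}$. By adjusting $K$ we may also assume that $L\geq L_0$ and $2e^{-L/2}\leq\varepsilon_0$. Define $Y$ by \eqref{Y}. It belongs to $\cA_{2r}\vee\alpha_x(\cA_{2r})\subset\cM$.

For $|y|\leq r$ the normal states $\sigma\circ\alpha_y$ and $\sigma$ agree on $\cA_r\vee\alpha_x(\cA_r)$, since they agree on products. So $\sigma(Y)=2e^{-L}$. The spectral projection $Q$ of $Y$ for $(e^{-L/2},\infty)$ thus has $\sigma(Q)\leq2e^{-L/2}$, and therefore $\omega(Q)\leq1/2$. Since $\log Y\leq\log2-\frac L2(1-Q)$, we obtain
\begin{equation}\label{meanlog}
\omega(\log Y)\leq\log2-L/4 .
\end{equation}

We now apply \eqref{conc} in the Lorentz frame in which $x$ is purely spatial. The norm $|y|$ is the maximum of $|\ell\cdot y|$ over lightlike $\ell$ with $\ell_0=1$. Hence a boost of rapidity $|\chi|\leq\log2$ changes it by a factor at most $2$. In the new frame $Y$ is therefore $(4L/r)$-regular and localized in two double cones of radius $4r$ which are spatial translates of each other. From $\omega(X)\leq\omega(Y)$, \eqref{Ypow}, \eqref{conc} and \eqref{meanlog} we get
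\[
\omega(X)\leq2\,\omega(Y^{2\theta})\leq4\exp\big(-\theta L/2+32C_0\theta^2L\big),\qquad0<\theta\leq1/8 .
\]
Take $\theta=1/(128C_0)$ and $\gamma_1=\theta/4$.
\end{proof}

\subsection{Counting local excitations}

If there were too many local excitations of low energy, their correlations would distinguish $\omega$ from $\sigma$ more sharply than Proposition \ref{power} allows.

\begin{Prop}\label{count}
The set $e^{-\beta H}\cB_r$ has order at most $q_1\equiv21/\gamma_1$.
\end{Prop}
\begin{proof}
Let $0<\mu\leq1$ and $n\in\mathbb N$, and suppose that $N(e^{-\beta H}\cB_r,2\mu)>(9n)^n$. Then there is a family of more than $(9n)^n$ selfadjoint contractions $A\in\cA_r$ whose vectors $e^{-\beta H}A\Om$ have mutual distances greater than $2\mu$.

We construct selfadjoint contractions $A_1,\dots,A_n\in\cA_r$ with
\begin{equation}\label{orth}
\|e^{-\beta H}A_i\Om\|>\mu,\qquad|\omega(A_iA_j)|\leq n^{-1/2}\quad(i\neq j).
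\end{equation}
Cover the unit disc by at most $9n$ squares of side $n^{-1/2}$. Suppose that $A_1,\dots,A_k$ have been chosen, with $0\leq k<n$. By the pigeonhole principle the family has two distinct members $A',A''$ such that, for each $i\leq k$, the numbers $\omega(A_iA')$ and $\omega(A_iA'')$ lie in a common square. Take $A_{k+1}\equiv(A'-A'')/2$.

Apply Lemma \ref{boost} to the vectors $A_i\Om$ and average over $i$. We find a point $x\in\Gamma_\beta$ with
\[
\frac1n\sum_i|\omega(A_i\alpha_x(A_i))|\geq\mu^{10}.
\]
By locality the numbers $\omega(A_i\alpha_x(A_i))$ are real. Let $\epsilon_i=\pm1$ be their signs and put
\[
Z\equiv\frac1n\sum_i\epsilon_iA_i\alpha_x(A_i).
\]
This is a selfadjoint contraction in $\cA_r\vee\alpha_x(\cA_r)$ with $\omega(Z)\geq\mu^{10}$. On the other hand, by \eqref{orth},
\[
\sigma(Z^2)=\frac1{n^2}\sum_{i,j}\epsilon_i\epsilon_j\,\omega(A_iA_j)^2\leq\frac2n .
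\]
Proposition \ref{power}, applied to $Z^2$, gives $\mu^{20}\leq\omega(Z^2)\leq K(2/n)^{\gamma_1}$. Thus $n\leq K'\mu^{-20/\gamma_1}$, with $K'$ independent of $\mu$ and $n$.

For the least integer $n$ exceeding this bound, our initial supposition must fail. So $\log N(e^{-\beta H}\cB_r,2\mu)\leq n\log(9n)\leq K''\mu^{-21/\gamma_1}$.
\end{proof}

\subsection{Proof of Theorem \ref{converse}}

Put $p_1\equiv\max\{55,18q_1+1\}$ and consider the statement
\begin{equation}\label{star}
\text{for every $r$ there is $R>r$ with }T_{R,r}\in\cS_{p_1}.
\end{equation}

{\it (i) implies \eqref{star}.} Given $r$, choose $D>2r$ such that $\cA_{2r}\subset\cA_D$ is split, and put $\beta\equiv\max\{2,b_0\}D$. Then $\beta\geq D+2r$ and $\beta\geq b_0r$. By Proposition \ref{count}, and Corollary \ref{triple} with $R=r$, the set $e^{-\beta H}\cK_r$ has order at most $3q_1$. The inclusion $\cO_r\subset\cO_{r+2\beta}$ has margin $2\beta$, so Proposition \ref{sing} gives $T_{r+2\beta,r}\in\cS_{p_1}$.

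{\it (iii) implies \eqref{star}.} Nuclearity of $\Theta_{\beta,r}$ persists when $\beta$ increases, so we may assume $\beta\geq b_0r$. By Lemma \ref{cover}(c), $e^{-\beta H}\cB_r$ has order at most $3$. As before, $T_{r+2\beta,r}\in\cS_{55}$.

{\it \eqref{star} implies (ii) and (iv).} Given $r$ and $0<p\leq1$, apply \eqref{star} $k$ times in succession, with $k\geq5p_1/p$. Call the last radius $R$. By Lemma \ref{chain}, both $T_{R,r}$ and $T_{\cO_R,\cO_r}(1/20)$ belong to $\cS_p$. By Corollary \ref{bdl}, $e^{-2RH}\D_{\cO_R}^{-1/20}$ is bounded. So $\Theta_{2R,r}$ is $p$-nuclear, by \eqref{fact}.

Clearly (iv) implies (iii). That (ii) implies (i) is essentially known \cite{BDL1,BDL3}; see Lemma \ref{tosplit}. The four conditions are therefore equivalent.

If the net has the split property, we can take $D=3r$ at every step. Each step then multiplies the radius by a number depending only on $d$, and the number of steps depends only on $p$ and $d$. This gives $c_p$.\qed

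\medskip

The next corollary sharpens the compactness obtained from the split property in \cite{BDL2}. Let $P_E$ be the spectral projection of $H$ for $[0,E]$.

\begin{Cor}
If $d\geq3$ and the distal split property holds, then the map $A\in\cA(\cO)\mapsto P_EA\Om$ is $p$-nuclear for every double cone $\cO$, every $E>0$ and every $0<p\leq1$.
\end{Cor}
\begin{proof}
This map is $P_Ee^{\beta H}\Theta_{\beta,\cO}$, where $\beta$ may be chosen as in (iv).
\end{proof}

\section{Conformal nets and free fields}\label{secmodels}

\subsection{The trace class condition}

Let $\cA$ be a conformally covariant local net in the sense of \cite{BGL}. Its conformal Hamiltonian $L_0$ generates the rotations in the M\"obius subgroup which acts on the time axis.

We use two known facts. First, by \cite{BGL} the modular group of $\cA_r$ is the one-parameter subgroup of this M\"obius group that preserves the interval $(-r,r)$. Second, by \cite[Prop.\ 3.1]{BDL3}, in any positive energy representation of the universal cover of the M\"obius group, the operator $\D_{(-R,R)}^{1/4}\D_{(-r,r)}^{-1/4}$ equals $(r/R)^{L_0}$ up to unitary factors on the left and on the right. Hence
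\begin{equation}\label{char}
\|T_{R,r}\|_1=\Tr(e^{-sL_0}),\qquad s=\log(R/r).
\end{equation}

\begin{Cor}
Let $\cA$ be a conformal local net with $d\geq3$.
\begin{itemize}
\item[\rm(a)] BW-nuclearity holds if and only if $\Tr(e^{-sL_0})<\infty$ for all $s>0$.
\item[\rm(b)] Some inclusion $\cA_r\subset\cA_R$ is split if and only if $\Tr(e^{-sL_0})<\infty$ for some $s>0$. In this case $L_0$ has discrete spectrum with finite multiplicities.
\item[\rm(c)] If $\cA$ has the split property, then $\Tr(e^{-sL_0})<\infty$ for all $s\geq\log c_1$, a threshold which depends only on $d$.
\end{itemize}
\end{Cor}
\begin{proof}
Part (a) follows from \eqref{char}, Theorem \ref{equiv} and the last sentence of Section \ref{easy}. By dilation covariance, one split inclusion gives condition (i) of Theorem \ref{converse}. So (b) and (c) follow from that theorem and \eqref{char}.
\end{proof}

\subsection{$L^2$-nuclearity for the massive scalar field}

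For $d=3$ the next statement follows from Theorem \ref{equiv}, since BW-nuclearity was verified for this model in \cite{BW}. Section \ref{secmod} gives a direct proof which also covers low dimensions.

\begin{Prop}\label{free}
The net of the free scalar field of mass $m>0$ on $\RR^{1+d}$ is $L^2$-nuclear for every $d\geq1$.
\end{Prop}
\begin{proof}
Let $\cO\Subset\tO$ have margin $\delta$, with $\cO\subset\cO_r$. The modular operators and conjugations are the second quantizations of their restrictions to the one-particle space $\cH_1=L^2(\RR^d)$ \cite{EO}. So $T(z)$ is the second quantization of its restriction $T_1(z)$. With $T_1\equiv T_1(1/4)$, it suffices to show that $T_1\in\cS_1$ and $\|T_1\|<1$, for then $\|T_{\tO,\cO}\|_1=\det(1-|T_1|)^{-1}$.

On $\cH_1$ the Hamiltonian is $\varpi\equiv(m^2-\nabla^2)^{1/2}$. The vectors of $\cH_1$ fixed by $J\D^{1/2}$ are limits of vectors
\[
\xi=\varpi^{-1/2}f+i\varpi^{1/2}g,\qquad\|\xi\|^2=\|\varpi^{-1/2}f\|^2+\|\varpi^{1/2}g\|^2,
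\]
with $f,g$ real test functions supported in the ball of radius $r$. Let $\chi\in C_c^\infty(\RR^d)$ be equal to $1$ on this ball. Then $e^{-\delta\varpi/2}\xi=V_-\varpi^{-1/2}f+iV_+\varpi^{1/2}g$, where
\[
V_\pm\equiv e^{-\delta\varpi/2}\varpi^{\pm1/2}\chi\,\varpi^{\mp1/2}.
\]
These operators have kernels in the Schwartz space, so their singular values decrease faster than any power. By Lemma \ref{cover}(b), the vectors $e^{-\delta\varpi/2}\xi$ with $\|\xi\|\leq1$ form a set of order at most $1/7$. The proof of Proposition \ref{sing}, carried out in $\cH_1$, gives $T_1\in\cS_1$.

Suppose that $\|T_1\|=1$. By compactness there is a unit vector $\zeta$ with $\|T_1\zeta\|=1$. The function $z\mapsto(T_1\zeta,T_1(z)\zeta)$ attains its maximal modulus at $z=1/4$, so it is constant. Hence $T_1(z)\zeta$ is constant, and equal to $T_1(0)\zeta=\zeta$. Taking $z=it$ and $z=1/4+it$ in \eqref{Tprop} we find
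\[
T_1\D^{-it}\zeta=\tilde\D^{-it}\zeta=\D^{-it}\zeta .
\]
So $T_1$ is the identity on the span of the vectors $\D^{it}\zeta$. This span is then finite dimensional, and it contains an eigenvector $\xi$ of $\D$. For this vector $\|\tilde\D^{1/4}\xi\|^2=\|\xi\|\,\|\D^{1/2}\xi\|$. Corollary \ref{holder} now gives $1\leq e^{-m\delta/6}$, a contradiction.
\end{proof}

\section{Appendix}

\subsection{Covering numbers}\label{appcov}

\begin{Lemma}\label{cover}
Let $V$ be a bounded operator between Hilbert spaces and $\Sigma$ the image of the unit ball under $V$.
\begin{itemize}
\item[\rm(a)] If $\Sigma$ has order at most $q$, then $s_n(V)\leq Kn^{-1/q}$.
\item[\rm(b)] If $s_n(V)\leq Kn^{-1/q}$, then $\Sigma$ has order at most $q'$ for every $q'>q$.
\item[\rm(c)] A nuclear map from a Banach space to $\cH$ maps the unit ball onto a set of order at most $3$.
\end{itemize}
\end{Lemma}
\begin{proof}
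(a) The operator $V$ is compact, and $\Sigma$ contains a ball of radius $s_n(V)$ in a subspace of dimension $n$. Comparison of volumes gives $N(\Sigma,s_n(V)/2)\geq2^n$.

(b) For some $n\leq K'\mu^{-q}$, the set $\Sigma$ lies within distance $\mu/2$ of a ball of radius $\|V\|$ in a subspace of dimension $n$. So $N(\Sigma,\mu)\leq(K''/\mu)^{2n}$.

(c) Write the map as $\sum_kt_kf_k(\cdot)y_k$ with $\|f_k\|=\|y_k\|=1$, $t_k\geq0$ and $\sum t_k<\infty$. It is the bounded map $A\mapsto(\sqrt{t_k}f_k(A))_k\in\ell^2$ followed by the Hilbert-Schmidt operator $e_k\mapsto\sqrt{t_k}\,y_k$. Apply (b) with $q=2$.
\end{proof}

\subsection{The split property without factoriality}

We have not assumed the local algebras to be factors, so we include the following argument, cf.\ \cite{BDF} and \cite[Sect.\ 5.1]{BDL3}.

\begin{Lemma}\label{tosplit}
If $r<r_1<R_1<R$ and $T_{R_1,r_1}\in\cS_1$, then $\cA_r\subset\cA_R$ is split.
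\end{Lemma}
\begin{proof}
For $A\in\cA_{r_1}$ and $B\in\cA_{R_1}'$ we have
\[
\omega(BA)=\big(\D_{\cO_{R_1}}^{-1/4}B^*\Om,\ T_{R_1,r_1}\D_{\cO_{r_1}}^{1/4}A\Om\big).
\]
Expanding the trace class operator writes this functional as an absolutely convergent sum of products of normal functionals. So it extends to a normal state of $\cA_{r_1}\bar\otimes\cA_{R_1}'$. Its GNS representation is a normal homomorphism $\pi$ on $\cH$ with $\pi(A\otimes B)=AB$. We must show that $\pi$ is faithful on $\cA_r\bar\otimes\cA_R'$.

Let $Q_1\neq1$ be the unit of the kernel of $\pi$, and let $Q$ be a projection in $\cA_r\bar\otimes\cA_R'$ with $\pi(Q)=0$. Put $W(t)\equiv e^{itH}\otimes e^{itH}$. For small $|t|$ we have
\[
\pi(W(t)QW(-t))=e^{itH}\pi(Q)e^{-itH}=0,
\]
and so $(1-Q_1)W(t)Q=0$. By positivity of the energy this holds for all $t$. Taking the mean over $t$, we find that $(1-Q_1)\,\Om\otimes\Om=0$ or $Q\,\Om\otimes\Om=0$. Since $\Om\otimes\Om$ is separating and $Q_1\neq1$, it follows that $Q=0$.
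\end{proof}

\section{Concluding comments}

The distal split property does not imply nuclearity for all $\beta>0$. Infinite families of free fields with an exponentially growing density of masses are counterexamples \cite{DDFL}. We do not know whether the full split property implies it. Our method uses the splitting only at a distance comparable with the size of the region, and so it cannot exclude a maximal temperature.

The hypothesis $d\geq3$ enters only through the last step of Proposition \ref{transport}. The estimate \eqref{H} fails for $d=2$, and we have not decided whether Theorems \ref{equiv} and \ref{converse} remain true for $d\leq2$.

Finally, the nuclear norms obtained from the split property depend on the number $\varepsilon_0$ in the proof of Proposition \ref{power}, over which we have no control. It would be interesting to find a quantitative form of the split property which yields the bounds needed to construct thermal states \cite{BJ}.

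\end{document}
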